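\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\Z}{\mathsf{Z}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\en}{\mathsf{e}}
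\newcommand{\QMod}{\mathsf{QMod}}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}
\title[Paramodular forms and the STU model]{Paramodular forms and the Gromov-Witten theory of the STU model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The STU model is a Calabi-Yau threefold fibered in K3 surfaces over $\p^1$. Fix a degree $d\geq 2$ over the base and sum its Gromov-Witten partition function over all genera and all fiber classes. We prove that the result, multiplied by an explicit infinite product, is a meromorphic Siegel paramodular form of level $d-1$ with poles on Humbert surfaces. Equivalently, it is a modular form for the lattice $U\oplus U\oplus(2-2d)$, and the genus parameter is one of the three modular variables. For this threefold and these degrees, this answers the question of Oberdieck and Williams on the modularity of K3 fibrations. Their orthogonal quasimodular forms appear as Taylor coefficients.

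The proof has three parts: (i) a convergence criterion for formal Fourier-Jacobi series with poles, (ii) a degeneration to the Schoen threefold, and (iii) wall-crossing for Bridgeland stability conditions on the K3 fibers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper determines the modular behaviour of curve counts on a K3-fibered Calabi-Yau threefold in every degree $d\ge2$ over the base. We recall the problem, state the result, and then describe the proof.

\subsection{K3 fibrations}
Let $X\to\p^1$ be a Calabi-Yau threefold fibered in K3 surfaces which are polarized by a lattice $L$. Oberdieck and Williams \cite{OW} ask what kind of modular object is obtained by summing the Gromov-Witten invariants of $X$ over all classes of a fixed degree over the base. Mirror symmetry points to the orthogonal group of $U\oplus L$. For the isotrivial fibration of the Enriques threefold they conjecture that the potentials are quasimodular forms for this group. When the fibers vary in moduli, they find that already in degree zero the natural completion of the potentials fails to be almost-holomorphic, and they leave the problem open. Their test case is the STU model.

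We show that for the STU model the answer becomes simple once one sums over the genus. The partition function is then modular, with no anomaly, for a \emph{larger} orthogonal group which depends on the degree.

\subsection{The STU model}
Let $X\to\p^1\times\p^1$ be a general Calabi-Yau Weierstrass fibration with section $\Sigma$, and let $\omega_1,\omega_2$ be the pullbacks of the point classes of the two factors. The first projection $\pi:X\to\p^1$ is a K3 fibration. The classes
\[ L_1=\omega_1+\omega_2,\qquad L_2=\Sigma+\omega_1+\omega_2 \]
span a hyperbolic plane $U$ on its fibers. Let $N_{g,\beta}$ be the Gromov-Witten invariants of $X$, and define $\Z_d$ by
\begin{equation}\label{eq:Z}
\sum_{d\geq0}\Z_d\,Q^d=\exp\Big(\sum_{g\geq0}\sum_{\beta>0}N_{g,\beta}\,u^{2g-2}Q^{\omega_1\cdot\beta}q_1^{L_1\cdot\beta}q_2^{L_2\cdot\beta}\Big).
\end{equation}
The coefficients of $\Z_d$ are rational functions of $p=e^{iu}$, which we expand in ascending powers of $p$.

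Let $E_4,E_6$ be the normalized Eisenstein series, $\Delta$ the discriminant, and
\[ \phi_{-2,1}=(p-2+p^{-1})\prod_{n\geq1}\frac{(1-pq^n)^2(1-p^{-1}q^n)^2}{(1-q^n)^4}. \]
For a vector $\lambda$ in the $E_8$-lattice define even integers $c_\lambda(n,k)$ by expanding, in $|q|<|p|<1$,
\begin{equation}\label{eq:psi}
\psi_\lambda=\frac{2E_6}{\Delta\,\phi_{-2,1}}\sum_{\alpha\in E_8}q^{\alpha^2/2}p^{(\alpha,\lambda)}=\sum_{n\geq-1}\sum_k c_\lambda(n,k)q^np^k .
\end{equation}
Choose any $\lambda$ with $\lambda^2=2d$ and set $a(n,k)=c_\lambda(n,k)-c_0(n,k)$. These numbers vanish for $n<0$, and for fixed $n$ they vanish for $|k|\gg0$. Define
\[
\mathsf B_\lambda=(q_1q_2)^{5d}\prod_{k>0}(p^k-2+p^{-k})^{a(0,k)/2}\prod_{\substack{m,n\geq0\\(m,n)\neq(0,0)}}\prod_{k\in\BZ}(1-q_1^mq_2^np^k)^{a(mn,k)} .
\]

\begin{thm}\label{thm:main}
For every $d\geq2$ the series
\[ \Phi_d=\mathsf B_\lambda\cdot\Z_d/\Z_0 \]
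is the expansion of a meromorphic paramodular form of level $d-1$ and weight $\kappa=\frac12\sum_{\alpha^2=2}|(\alpha,\lambda)|$. That is, $\Phi_d$ is a quotient of the Fourier expansions of two holomorphic modular forms for the extended paramodular group $K(d-1)^+$. Its polar divisor is a union of Humbert surfaces.
\end{thm}

For example, $\Phi_2$ is a meromorphic Siegel modular form of weight $92$ for $\mathrm{Sp}_4(\BZ)$. In general $K(d-1)^+$ acts as an orthogonal group of the lattice $U\oplus U\oplus(2-2d)$. Here $U\oplus(2-2d)$ is the Picard lattice of the Hilbert scheme of $d$ points on a very general $U$-polarized K3 surface. Most elements of the group mix the genus parameter $u$ with the K\"ahler parameters, so they cannot be seen in any fixed genus.

The elements which preserve the divisor $u=0$ give the link with \cite{OW}. Let $G_2=-\frac1{24}+\sum_{n\ge1}\sum_{a|n}aq^n$ and write $\Phi_d=\sum_j\Phi_{d,j}u^j$.

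\begin{cor}\label{cor:quasi}
Let $d\ge2$. There is a non-zero modular form $g$ for $O^+(U\oplus U)$ such that every $\Phi_{d,j}$ is an element of weight $\kappa+j$ of the localized ring of quasimodular forms $\QMod(O^+(U\oplus U))[1/g]$. Moreover
\[ \frac{d}{dG_2(q_2)}\Phi_{d,j}=2(d-1)\,q_1\frac{d}{dq_1}\Phi_{d,j-2}. \]
\end{cor}

Thus in these degrees the failure of meromorphic quasimodularity is accounted for by the product $\mathsf B_\lambda$.

We expect the analogue of Theorem~\ref{thm:main}, with the lattice $U\oplus L\oplus(2-2d)$, for every $L$-polarized K3-fibered Calabi-Yau threefold. We prove it only for the STU model, and our proof gives no explicit bound on the polar divisor.

\subsection{Outline of the proof}
The paramodular group is generated by a Jacobi group and the involution $q_1\leftrightarrow q_2$. Invariance under the involution follows from a theorem of Buelles and Moreira \cite{BM}. The modular transformation law of the Jacobi group is proved in Section~\ref{sec:elliptic}, as a statement about Laurent series in $u$. We degenerate $X$ to a Schoen threefold and eight caps, and determine the caps from their vanishing cohomology.

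The main difficulty is to pass from these formal symmetries to a function on the Siegel half space. The convergence theorem of \cite{AIP} needs holomorphic Jacobi forms as coefficients, and so all poles of $\Phi_d$ have to be cleared first. This includes poles along walls of the positive cone of the Hilbert scheme which stay away from the Fourier-Jacobi cusp. We cross these walls in Section~\ref{sec:K3}, using Donaldson-Thomas invariants of objects whose restriction to the generic fiber of $\pi$ is Bridgeland stable. This controls the poles only on compact subsets of the cone. Part~1 shows that such control is enough (Theorem~\ref{thm:criterion}).

\subsection{Related work}
The series $\Z_0$ was predicted from heterotic duality, starting with \cite{HM}, and computed in \cite{KMPS,PT}. For positive degree, expressions in modular forms have been obtained one genus at a time from mirror symmetry, see \cite{HeM,BHW,DPS}. Anomaly equations for a K3 fibration are discussed in \cite[App.~B]{OP}. Huang, Katz and Klemm \cite{HKK} predicted the Jacobi property for elliptic threefolds, see also \cite{OS,OP}. A Siegel form having the genus parameter as a variable is known for $K3\times E$ \cite{OP1} and for the Schoen threefold in degree one \cite{OP}. In both cases it is the Igusa cusp form.

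Our dimension count in Section~\ref{sec:criterion} follows the method of Aoki \cite{Aoki}, as developed in \cite{IPY,BR,AIP}. The triangular use of the degeneration formula goes back to \cite{MP}, and vanishing cycles of del Pezzo surfaces were used to count rational curves on threefolds in \cite{BG}. The principle that wall-crossing re-expands a rational function is due to Beentjes, Calabrese and Rennemo \cite{BCR}. For trivial fibrations, objects like ours are the quasimaps of Nesterov \cite{Nes}. We use the stability conditions in families of \cite{BLMNPS} and their extension to singular fibers by Liu and Mao \cite{LM}.

\part{Paramodular forms}

\section{Preliminaries}
We write $q=e^{2\pi i\tau}$, $q_j=e^{2\pi i\tau_j}$ and $p=e^{2\pi iz}=e^{iu}$.

\subsection{Jacobi forms}
The weak Jacobi forms of even weight form the polynomial ring $\BC[E_4,E_6,\phi_{-2,1},\phi_{0,1}]$, see \cite[\S9]{EZ}. If a monomial $q^np^k$ occurs in a weak Jacobi form of index $\nu$, then $|k|\leq\nu+2n$.

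\begin{defn}
A \emph{formal Jacobi form} of weight $\kappa$ and index $\nu$ is a Laurent series
\[ \phi=\exp(2\nu G_2u^2)\sum_{j\gg-\infty}g_ju^j, \]
where $g_j\in\BC[E_4,E_6,\Delta^{\pm1/2}]$ has weight $\kappa+j$.
\end{defn}

Equivalently, the $u^j$-coefficient of $\phi$ lies in $\QMod[\Delta^{-1/2}]$ and has weight $\kappa+j$, and $\frac{d}{dG_2}\phi=2\nu u^2\phi$. Weights and indices add under products. If the leading coefficient is a non-zero constant, the inverse is again a formal Jacobi form. Examples are the expansions at $z=0$ of Jacobi forms with poles at the cusp and along torsion sections.

\begin{lem}\label{lem:formal}
Let $\phi=\sum_{n\geq0}f_n(p)q^n$, where $f_n(p)=f_n(1/p)$ is a Laurent polynomial of degree at most $n+O(1)$. If the $u$-expansion of $\phi$ is a formal Jacobi form of even weight $\kappa$ and index $\nu\in\BZ_{\geq0}$, then $\phi$ is a weak Jacobi form.
\end{lem}
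\begin{proof}
Consider pairs $(\chi_1,\chi_2)$ of weak Jacobi forms of weights $0,\kappa$ and indices $N,N+\nu$. They form a space of dimension $N^2/6+O(N)$. The $q^n$-coefficient of $\chi_1\phi-\chi_2$ is a polynomial in $p-2+p^{-1}$ of degree at most $N+2n+O(1)$.

Suppose that $\chi_1\phi-\chi_2=O(q^n)$. Then its coefficients $g_j$ vanish for $\kappa+j<12n$. So the polynomial is divisible by $(p-2+p^{-1})^{6n-\kappa/2}$, and its vanishing imposes at most $\max(0,N-4n+O(1))$ linear conditions. Summing over $n$ gives $N^2/8+O(N)$ conditions. For large $N$ we therefore have $\chi_1\phi=\chi_2$ with $\chi_1\neq0$. Cancel common factors of $\chi_1$ and $\chi_2$.

View the $\chi_i$ as binary forms in $\phi_{-2,1},\phi_{0,1}$ over the algebraic closure of $\BC((q))$. If $\chi_1$ has positive index, it has a root which is not a root of $\chi_2$. The ratio $\phi_{0,1}/\phi_{-2,1}$ is a multiple of the Weierstrass function, so by Tate's uniformization this root is attained at a point $p$ of valuation in $[-\frac12,\frac12]$. The series $\phi$ converges $q$-adically there, which is a contradiction. Hence $\chi_1$ is a modular form and $\phi=\sum_i(h_i/\chi_1)\phi_{-2,1}^i\phi_{0,1}^{\nu-i}$ for modular forms $h_i$. Since $\phi_{-2,1}=-u^2+\ldots$ and $\phi_{0,1}=12+\ldots$, comparing $u^{2i}$-coefficients shows inductively that each $h_i/\chi_1$ is holomorphic, also at the cusp.
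\end{proof}

For a weak Jacobi form $\phi=\sum c(n,k)q^np^k\neq0$ and real $y$ set
\[ o_\phi(y)=\min\{n+ky: c(n,k)\neq0\}. \]
This is a concave function of $y$.

\begin{lem}\label{lem:mean}
If $\phi$ has weight $\kappa$ and index $\nu$, then $\int_0^1(o_\phi(y)+\nu y^2)\,dy\leq\kappa/12$.
\end{lem}
\begin{proof}
For a prime $N$ and $0\leq a,b<N$, not both zero, let $\phi_{a,b}=q^{\nu a^2/N^2}\phi(\tau,\frac{a\tau+b}{N})$. For large $N$ none of these vanishes identically. The group $\mathrm{SL}_2(\BZ)$ permutes the functions $|\phi_{a,b}|\,\mathrm{Im}(\tau)^{\kappa/2}$. By the valence formula, $\prod\phi_{a,b}$ has order at most $\kappa(N^2-1)/12$ at the cusp. The order of $\phi_{a,b}$ is at least $o_\phi(a/N)+\nu a^2/N^2$. Divide by $N^2$ and let $N\to\infty$.
\end{proof}

\subsection{Paramodular forms}
Fix $t\geq1$. For $\xi=(m,n,k)\in\BZ^3$ write $x^\xi=q_1^mq_2^np^k$. A real vector $\ell=(y_1,y_2,y_3)$ is viewed as the linear form $y_1m+y_2n+y_3k$. The positive cone and its dual are
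\[ \CC=\{\ell: y_1,y_2>0,\ y_1y_2>ty_3^2\},\qquad \CC^\vee=\{\xi: m,n\geq0,\ 4tmn\geq k^2\}. \]
The set of $(\tau_1,\tau_2,z)$ with imaginary part in $\CC$ is the tube domain of $U\oplus U\oplus(-2t)$. The matrix $\left(\begin{smallmatrix}\tau_2&z\\z&\tau_1/t\end{smallmatrix}\right)$ identifies it with the Siegel half space. The group $K(t)^+$ is generated by the Jacobi group in $(\tau_2,z)$ and the involution $\tau_1\leftrightarrow\tau_2$, see \cite{Gri}.

Let $\M$ be the ring of modular forms of even weight for $K(t)^+$. Its weight $\kappa$ part has dimension asymptotic to a positive multiple of $\kappa^3$. Humbert surfaces are the rational quadratic divisors of the lattice. They include the components of the sets $\{x^\xi=1\}$, and their images in the Baily-Borel compactification are algebraic. Hence there are non-zero forms in $\M$ which vanish to any given order on finitely many of them. We call a series \emph{symmetric} if it is invariant under $q_1\leftrightarrow q_2$.

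\begin{thm}[Aoki-Ibukiyama-Poor \cite{AIP}]\label{thm:AIP}
A symmetric formal series $\sum_{m\geq0}\phi_m(\tau_2,z)q_1^m$, where $\phi_m$ is a holomorphic Jacobi form of even weight $\kappa$ and index $tm$, is the expansion of a form in $\M$.
\end{thm}

\subsection{Rings of series}
Let $\CR=\BC((p))[[q_1/q_2,q_2]][q_1^{-1},q_2^{-1}]$. A formal sum $\sum c_\xi x^\xi$ is \emph{$\ell$-finite} if for every $C$ it has only finitely many terms with $\ell(\xi)\leq C$. The forms $\ell$ for which a given sum is $\ell$-finite form a convex cone. On the ring of $\ell$-finite sums, the minimum $\ord_\ell$ of $\ell$ on the support is a valuation.

Let $\ell=(y_1,y_2,1)\in\CC$ be rational and let $h=(h_1,h_2,0)$ with integers $h_1>h_2>0$. Among the sums on whose support $h$ is bounded below, let $\CS=\CS_{\ell,h}$ consist of the $\ell$-finite ones. Let $\widehat\CS$ consist of those which have, for every $C$, finitely many terms with $h(\xi)\leq C$ and $\ell(\xi)\leq C$. Then $\widehat\CS$ is a domain containing $\CS$ and $\CR$, and $\M\subset\CS\cap\CR$.

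\begin{lem}\label{lem:prime}
Let $\xi$ be primitive with $h(\xi)>0>\ell(\xi)$, and let $\zeta$ be a root of unity. Then $P=1-\zeta x^\xi$ is a prime element of $\CS$. The $P$-adic valuation of a form in $\M$ is its order along the Humbert surface $P=0$.
\end{lem}
\begin{proof}
Choose $\theta>0$ such that $\ell'=\ell+\theta h\in\CC$ vanishes on $\xi$. An element of $\CS$ is $\ell'$-finite, so its part supported on a coset of $\BZ\xi$ is a Laurent polynomial. Setting $x^\xi=\zeta^{-1}$ thus defines a homomorphism from $\CS$ to the domain of $\ell'$-finite sums on $\BZ^3/\BZ\xi$. If an element maps to zero, each of these Laurent polynomials is divisible by $P$. Each quotient is supported in the convex hull of the support of the dividend, so the quotients sum to an element of $\CS$. Hence the kernel is $P\CS$. For a form in $\M$, apply this to its derivatives with respect to $x^\xi$.
\end{proof}

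\section{A modularity criterion}\label{sec:criterion}

\begin{thm}\label{thm:criterion}
Let $\kappa$ be even and let $\Phi\in\CR$ involve only non-negative powers of $q_1$. Assume:
\begin{enumerate}
\item[(P)] For some $N$, every $q_1^mq_2^n$-coefficient of $\prod_{a=1}^N(p^a-2+p^{-a})^N\cdot\Phi$ is a Laurent polynomial invariant under $p\mapsto1/p$.
\item[(S)] Every homogeneous part of $\Phi$ with respect to $(q_1,q_2)$ is the expansion of a symmetric rational function.
\item[(J)] The $q_1^m$-coefficient of $\Phi$ is a formal Jacobi form of weight $\kappa$ and index $tm$.
\item[(W)] For a dense set of rational $\ell=(y_1,y_2,1)\in\CC$ there are a form $h$ and a finite product $D$ of binomials $1-x^\xi$ with $h(\xi)>0>\ell(\xi)$, such that $D\Phi\in\CS_{\ell,h}$.
\end{enumerate}
Then $\Phi$ is a quotient of two forms in $\M$. It has weight $\kappa$, and its poles lie on Humbert surfaces.
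\end{thm}

\begin{proof}
Call the forms $\ell$ in (W) admissible. Their mirror images are the forms $(y_1,y_2,-1)$.

\emph{Step 1: Clearing finitely many poles.} Let $\epsilon=1/(6\sqrt t)$. The compact set
\[ \mathcal K=\{(ty^2+s,\,1,\,y): |y|\leq1,\ \epsilon\leq s\leq2\}\subset\CC \]
lies in the convex cone spanned by finitely many admissible forms and their mirror images. Choose $0\ne G\in\M$ vanishing to high order on the zeros of the corresponding products $D$ and of the product in (P). Put $F=G\Phi$. Its $q_1^mq_2^n$-coefficients are Laurent polynomials invariant under $p\mapsto1/p$. By Lemma~\ref{lem:prime}, $F=(G/D)(D\Phi)$ lies in each of the chosen rings $\CS_{\ell,h}$. Hence there is $C\geq0$ such that
\begin{equation}\label{eq:K}
F\text{ is $\ell$-finite and }\ord_\ell F\geq-C\quad\text{for all }\ell\in\mathcal K.
\end{equation}

\emph{Step 2: $F$ is a symmetric series of weak Jacobi forms.} By \eqref{eq:K} for $\ell=(\epsilon,1,0)$ and $(2,1,0)$, every homogeneous part of $F$ is a Laurent polynomial. It is symmetric by (S). In particular $F$ has no negative powers of $q_2$. By \eqref{eq:K} for $y=\pm1$ and by (J), Lemma~\ref{lem:formal} applies to each $q_1^m$-coefficient of $F$.

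\emph{Step 3: $F$ is algebraic over $\M$.} Fix $J$, and let $V_w$ be the space of series $\sum_{j=0}^Ja_jF^j$ of total weight $w$ with $a_j\in\M$. Let $\phi\, q_1^m$ be the leading term of a non-zero element of $V_w$. By symmetry $o_\phi(0)\geq m$, and by \eqref{eq:K}
\[ o_\phi(y)+tmy^2\geq-\epsilon m-JC\qquad(0\leq y\leq1). \]
Concavity of $o_\phi$ between $0$ and $1/\sqrt t$ improves this to
\[ o_\phi(y)+tmy^2\geq m(1-\sqrt t\,y)^2-\epsilon m-JC\qquad(0\leq y\leq1/\sqrt t). \]
Lemma~\ref{lem:mean} now gives $m/(6\sqrt t)-JC\leq w/12$. So $m\leq\sqrt t\,w$ once $w$ is large. Summing the dimensions of the spaces of weak Jacobi forms of weight $w$ and index $tm$ over these $m$, we find
\[ \dim V_w\leq C'w^3\quad\text{for }w\gg0, \]
with $C'$ depending only on $t$. If $F$ were transcendental over $\M$, then $\dim V_w$ would be asymptotic to $(J+1)\dim\M_w$. This is impossible for large $J$.

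\emph{Step 4: Modularity.} By Step 3 there is $0\ne a\in\M$ such that $aF$ is integral over $\M$. Let $\ell$ be any admissible form. Then $DaF\in\CS_{\ell,h}$. For every prime factor $P$ of $D$ the $P$-adic valuation is non-negative on $\M$, hence on $aF$. So $aF\in\CS_{\ell,h}$. In the same way $\ord_\ell(aF)\geq0$. By density and the symmetry in $p$, the support of $aF$ lies in $\CC^\vee$. Thus its coefficients are holomorphic Jacobi forms, and $aF\in\M$ by Theorem~\ref{thm:AIP}. We conclude that $\Phi=aF/(aG)$ is a meromorphic modular form.

\emph{Step 5: Poles.} The polar divisor of $\Phi$ has finitely many components modulo $K(t)^+$. Choose $G$ in Step 1 again, so that in addition $F=G\Phi$ has no pole along any Humbert surface. We may arrange that $G$ does not vanish on a given irreducible divisor which is not a Humbert surface. It suffices to show that $F\in\M$.

By Lemma~\ref{lem:prime} the $P$-adic valuations of $F$ are non-negative. So $F$ is $\ell$-finite for all admissible $\ell$, and hence for all $\ell\in\CC$. As $F$ is a quotient of forms in $\M$, the function $\ell\mapsto\ord_\ell F$ is invariant under the arithmetic group by which the stabilizer of the cusp acts on $\CC$. If $\xi\notin\CC^\vee$, then $\ell(\xi)$ is unbounded below on any orbit of this group, as in the Koecher principle. Hence the support of $F$ lies in $\CC^\vee$, and Theorem~\ref{thm:AIP} applies.
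\end{proof}

\part{Curve counting}

\section{Basic properties of the STU model}\label{sec:basic}
From now on $d\geq2$ and $t=d-1$. The fibers of $\pi$ are integral K3 surfaces with at worst nodes \cite{KMPS}. We write a curve class as $(\omega_1\cdot\beta,L_1\cdot\beta,L_2\cdot\beta)$. The effective cone is spanned by the two rulings $(1,1,-1)$ and $(0,1,-1)$ of $\Sigma$ and the elliptic fiber $(0,0,1)$. We write $(m,n)>0$ if $(0,m,n)$ is effective and non-zero. We use four known results.

\begin{enumerate}
\item[(i)] The series \eqref{eq:Z} is the generating series of stable pair invariants in the variable $-p$ \cite{Pardon}. So the degree $d$ part $\DT_d$ of the series counting ideal sheaves is \cite{Br,Toda}
\begin{equation}\label{eq:DTPT}
\DT_d=\Z_d\prod_{k>0}(1-p^k)^{-k\,e(X)}.
\end{equation}
\item[(ii)] The logarithm of \eqref{eq:Z} has the Gopakumar-Vafa form
\[ \sum_{\beta>0}\sum_{g\geq0}\sum_{a\geq1}\frac{n_{g,\beta}}{a}(2-p^a-p^{-a})^{g-1}\big(Q^{\omega_1\cdot\beta}q_1^{L_1\cdot\beta}q_2^{L_2\cdot\beta}\big)^a, \]
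with finitely many non-zero $n_{g,\beta}$ for each $\beta$ \cite{IP,DIW}.
\item[(iii)] By the Katz-Klemm-Vafa formula \cite{PT} and the Noether-Lefschetz numbers of \cite{KMPS},
\begin{equation}\label{eq:KKV}
\Z_0=\prod_{(m,n)>0}\prod_k(1-q_1^mq_2^np^k)^{-c_0(mn,k)}.
\end{equation}
\item[(iv)] Let $\Z_{d}^{(j)}$ be the part of $\Z_d$ of degree $j$ in $(q_1,q_2)$. For all $d,j\ge0$ the series $\Z_d^{(j)}/\Z_0^{(0)}$ is the expansion of a symmetric rational function. This is \cite[Theorem 1.1]{BM} for the ruled divisor $\Sigma$ and the extremal class $(0,1,-1)$. The associated reflection exchanges the last two coordinates.
\end{enumerate}

\begin{lem}\label{lem:PS}
The series $\Phi_d$ satisfies \textup{(P)} and \textup{(S)}.
\end{lem}
\begin{proof}
The terms of (ii) which contribute to $\Z_d/\Z_0$ have $a\leq d$, and at most $d$ of them are multiplied. So $\Z_d/\Z_0$ satisfies (P). It satisfies (S) by (iv). The homogeneous parts of $\mathsf B_\lambda$ are symmetric Laurent polynomials invariant under $p\mapsto1/p$.
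\end{proof}

\section{The elliptic fibration}\label{sec:elliptic}

\subsection{Statement}
Let $Y\to S$ be a smooth Weierstrass threefold with section $\Sigma$ and fundamental line bundle $\mathcal L$, and set $W=\Sigma+\frac12c_1(\mathcal L)$. For $\bb\in H_2(S,\BZ)$ let $Z^Y_\bb$ be the series of disconnected Gromov-Witten invariants in the classes $\beta$ over $\bb$, weighted by $u^{2g-2}q^{W\cdot\beta}$. We discard maps having a connected component which is contracted in $S$. The same convention is used with insertions and for relative invariants. For the STU model $S=\p^1\times\p^1$ and $W=L_2$.

\begin{prop}\label{prop:J}
The series $Z^X_\bb$ is a formal Jacobi form of weight $0$ and index $\frac12\bb\cdot(\bb+K_S)$.
\end{prop}

\subsection{Rational elliptic surfaces}
Let $\varphi:R\to\p^1$ be a general rational elliptic surface with fiber class $F$. Then $H^2(R,\BQ)=\langle W,F\rangle\oplus E_8(-1)_\BQ$. Give weight $0$ to the classes $1,F$, weight $1$ to $E_8(-1)$, and weight $2$ to $W$ and the point class. The operator $\mathsf U=\varphi^*\varphi_*$ is self-adjoint, commutes with multiplication by $F$, and kills all classes of weight less than $2$. Let $\delta'\otimes\delta''=1\otimes F+F\otimes1$ be the pullback of the diagonal of $\p^1$. Let $\langle\ldots\rangle_{g,j}$ be the $q$-series of connected invariants of degree $j$ over $\p^1$, set to zero if $j=0$ and $2g-2+n\leq0$.

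\begin{thm}[{Oberdieck-Pixton \cite[Sections 5, 6]{OP}}]\label{thm:OP}\
\begin{enumerate}
\item[(a)] The series $\langle\tau_{a_1}(\gamma_1)\cdots\tau_{a_n}(\gamma_n)\rangle_{g,j}$ lies in $\Delta^{-j/2}\QMod$ and has weight $2g-2+\sum\mathrm{wt}(\gamma_i)$. Its derivative by $G_2$ is
\[ \langle\ldots,\delta',\delta''\rangle_{g-1,j}+\sum\langle\ldots,\delta'\rangle_{g_1,j_1}\langle\ldots,\delta''\rangle_{g_2,j_2}-2\sum_i\langle\ldots\tau_{a_i+1}(\mathsf U\gamma_i)\ldots\rangle_{g,j}, \]
where the middle sum runs over all splittings of genus, degree and markings.
\item[(b)] If $X'=R\times_{\p^1}S'\to S'$ is a Schoen threefold, then $Z^{X'}_\bb$ is a formal Jacobi form of weight $0$ and index $\frac12\bb\cdot(\bb+K_{S'})$.
\end{enumerate}
\end{thm}

Here the $E_8$-variables of \cite{OP} are set to zero. Part (b) is \cite[Theorems 1, 2 and Corollary 1]{OP} after division by the term of degree zero.

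\subsection{A projective bundle}
Consider $P=R\times_{\p^1}\BF_1\to\BF_1$. Let $f$ be the fiber class of $\BF_1$, let $e_\pm$ be disjoint sections with $e_\pm^2=\pm1$, and let $R_\pm\cong R$ be their preimages. Then $c_1(P)=2R_+$. Write $[k,l]=le_+-ke_-$ for the class of degree $k$ on $e_-$ and $l$ on $e_+$. For $k,l\ge0$ it is effective only if $k\leq l$.

Fix $0\neq\gamma\in E_8(-1)$ and let $\Gamma\in H^4(P)$ be its pushforward from $R_+$. Define an upper triangular matrix by
\[ M_{kl}=Z^P_{[k,l]}(\Gamma^{2l}),\qquad k,l\geq0, \]
where $\Gamma^{2l}$ stands for $2l$ insertions of $\Gamma$.

\begin{lem}\label{lem:M}
$M_{kl}$ is a formal Jacobi form of weight $2l$ and index $\binom l2-\binom k2$. The leading $u$-coefficient of $M_{kk}$ is a non-zero constant.
\end{lem}
\begin{proof}
We localize \cite{GP} with respect to the $\BC^*$-action on the fibers of $P\to R$. The fixed loci $R_\pm$ have normal Euler classes $\pm(\varepsilon+F)$, where $\varepsilon$ is the equivariant parameter.

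First, Theorem~\ref{thm:OP}(a) remains true for the theories of $R_\pm$ twisted by the normal bundle, with $\delta'\otimes\delta''$ multiplied by the Euler class. Indeed, it says that $d/dG_2$ acts on the total descendent potential by twice the Givental quantization of $\mathsf Uz$. By quantum Riemann-Roch \cite{CG}, the twisted potential is obtained by rescaling by the square root of the Euler class and exponentiating quantized operators $az^{2i-1}$, where $a$ is a combination of $1$ and $F$. These operations preserve weights and commute with $\mathsf Uz$. No constant arises from quantization, since $a\mathsf U$ is nilpotent.

In the localization graph sum, an edge of degree $e$ contributes the diagonal of $R$ times a function of $F$. This class has weight $2$. Its two flags carry insertions $a/(\omega-\psi)$ with $\omega=\pm(\varepsilon+F)/e$. The unstable vertices have the usual values
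\[ \Big\langle\frac a{\omega-\psi}\Big\rangle=\int\omega a,\qquad\Big\langle\frac a{\omega-\psi},b\Big\rangle=\int ab,\qquad\Big\langle\frac a{\omega-\psi},\frac b{\omega'-\psi}\Big\rangle=\int\frac{ab}{\omega+\omega'}, \]
with twisted integrals. So the connected series $\langle\Gamma^n\rangle^P_{g,\bb}$ lies in $\QMod[\Delta^{-1/2}]$ and has weight $2g-2+n$.

Now apply $d/dG_2$ to a vertex. The markings give no $\psi$-term, because $\mathsf U\gamma=0$. A flag gives
\[ -\frac{2\psi\,\mathsf Ua}{\omega-\psi}=2\mathsf Ua-\frac{2\omega\,\mathsf Ua}{\omega-\psi}. \]
The first summand supplies the splittings in which one factor is an unstable vertex carrying this flag. So the derivative is the genus reduction, plus all splittings including these, plus the action of $-2\omega\mathsf U$ on each flag. By the displayed values the same rule holds for unstable vertices, both sides being zero. The actions on the two flags of an edge cancel, as $\omega$ changes sign and $\mathsf U$ is self-adjoint. What remains is the localization formula for
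\begin{equation}\label{eq:HAEP}
\frac d{dG_2}\langle\Gamma^n\rangle_{g,\bb}=\langle\Gamma^n,\delta',\delta''\rangle_{g-1,\bb}+\sum\langle\Gamma^{n_1},\delta'\rangle_{g_1,\bb_1}\langle\Gamma^{n_2},\delta''\rangle_{g_2,\bb_2},
\end{equation}
where $\delta'\otimes\delta''$ is now the pullback of the diagonal of $\BF_1$.

The K\"unneth components involving $1$ contribute zero by the string equation. For the others we use the divisor equation. The only non-zero factor of degree zero over $\BF_1$ comes from constant maps of genus one. For a divisor $D$ on $\BF_1$ it equals $-\frac1{24}c_2(P)\cdot D=-\frac12f\cdot D$. So the right side of \eqref{eq:HAEP} is
\[ (\bb^2-f\cdot\bb)\langle\Gamma^n\rangle_{g-1,\bb}+\sum(\bb_1\cdot\bb_2)\langle\Gamma^{n_1}\rangle_{g_1,\bb_1}\langle\Gamma^{n_2}\rangle_{g_2,\bb_2}. \]
Exponentiating shows that the disconnected series has index $\frac12(\bb^2-f\cdot\bb)$. For $\bb=[k,l]$ this is $\binom l2-\binom k2$.

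A map of class $[k,k]=kf$ has at most $k$ connected components. So $M_{kk}$ starts with $(2k-1)!!\,\langle\Gamma,\Gamma\rangle_{0,f}^k\,u^{-2k}$. All vertices contributing to $\langle\Gamma,\Gamma\rangle_{0,f}$ have $j=0$, so it is a holomorphic quasimodular form of weight $0$. It equals its constant term $\gamma^2\neq0$, which counts fibers of $P\to R$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:J}}
Let $V\to\p^2$ be a general Weierstrass threefold with $\mathcal L=\CO(1)$, and let $R\subset V$ be the preimage of a line. Then $c_1(V)=2R$. The threefold $V$ is the blow-up of a point on a smooth sextic in $\p(1,1,1,2,3)$. So $H^2(V,\BQ)$ is spanned by $R$ and the section, and $\gamma$ pushes forward to zero in $H^4(V,\BQ)$.

Choose general sections $a_0,a_1,a_2$ of $-K_S$. Blow up $S\times\mathbb A^1_s$ at the eight points $a_0=a_1=s=0$, and pull back $V$ along the morphism $(a_0:a_1:sa_2)$. By Kleiman transversality this is a semistable degeneration near $s=0$. Its general fiber is a smooth Weierstrass model deformation equivalent to $X$. Its central fiber is
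\[ X'\cup V_1\cup\dots\cup V_8,\qquad X'=R\times_{\p^1}S',\quad S'=\mathrm{Bl}_8S. \]
Here $X'$ is a Schoen threefold, and $V_j\cong V$ is glued to the copy $R_j$ of $R$ over the exceptional curve $e_j$. The class $W$ extends over the family.

Relative maps to $(V,R)$ of degree $k$ with $l$ contact points have virtual dimension $k+l$, while relative insertions have degree at most $2l$. So the only non-zero invariant has $k$ transverse contacts with point conditions. Let $c_k$ be this invariant times the gluing factor $k!\,u^{2k}$. The same dimension count applies to $(P,R_+)$ in class $[k,l]$ without interior insertions, and defines $A_{kl}$ in the same way.

The dual relative condition is that of transverse contacts without constraint. With this condition, let $B_{kl}$ be the invariant of $(P,R_-)$ in class $[k,l]$ with insertions $\Gamma^{2l}$. Let $Y_{\mathbf k}$ be the invariant of $(X',\bigcup R_j)$ in the class $\bb_{\mathbf k}=\bb-\sum k_je_j$. It vanishes for all but finitely many $\mathbf k\in\BZ^8_{\geq0}$.

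Apply the degeneration formula \cite{Li} to the family above, and to the deformations to the normal cones of $\bigcup R_j\subset X'$, of $R\subset V$ and of $R_+\subset P$. In the last two we place the insertions of $\gamma$ on the new component. We obtain
\[ Z^X_\bb=\sum_{\mathbf k}Y_{\mathbf k}\prod_jc_{k_j},\qquad Z^{X'}_{\bb_{\mathbf k}}=\sum_{\mathbf l}Y_{\mathbf l}\prod_jA_{k_jl_j},\qquad\sum_kc_kB_{kl}=\delta_{l,0},\qquad M=AB. \]
The third equation holds because $\gamma$ vanishes in $V$. By Lemma~\ref{lem:M} the triangular matrices $M,A,B$ are invertible, and $cA^{-1}=(cB)M^{-1}$ is the first row of $M^{-1}$. Therefore
\begin{equation}\label{eq:Schoen}
Z^X_\bb=\sum_{\mathbf k}Z^{X'}_{\bb_{\mathbf k}}\prod_{j=1}^8(M^{-1})_{0k_j}.
\end{equation}
We have $M_{00}=1$. So $(M^{-1})_{0k}$ is a signed sum of products of the ratios $M_{l_{i-1}l_i}/M_{l_il_i}$ along chains $0=l_0<\dots<l_r=k$. It is thus a formal Jacobi form of weight $0$ and index $\binom k2$. By Theorem~\ref{thm:OP}(b), $Z^{X'}_{\bb_{\mathbf k}}$ has weight $0$ and index $\frac12\bb\cdot(\bb+K_S)-\sum_j\binom{k_j}2$. The claim follows from \eqref{eq:Schoen}. \qed

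\section{The K3 fibration}\label{sec:K3}

\subsection{Statement}
The goal of this section is the following.

\begin{prop}\label{prop:W}
The series $\Phi_d$ satisfies \textup{(W)}.
\end{prop}

Fix a rational form $\ell=(y_1,y_2,1)\in\CC$ and put $y=y_1L_1+y_2L_2$. Choose an integral divisor $D_0\in\langle L_1,L_2\rangle$ such that $y+D_0$ is a positive multiple of a $\pi$-ample class $H=h_1L_1+h_2L_2$, where $h_1>h_2>0$ are integers. Set
\[ h=(h_1,h_2,0),\qquad\ell_\theta=\ell+\theta h\quad(\theta\geq0). \]
We will show that $\ell_\theta$ is admissible for all sufficiently small rational $\theta>0$. Intersection numbers of divisors are taken on a fiber.

Let $\Lambda\cong U\oplus U$ be the lattice of vectors $w=(r,\beta,s)$ with $\beta=(m,n)$ and $w^2=\beta^2-2rs=2mn-2rs$. A complex on a fiber has the Mukai vector
\[ (\rk,\ L_1\cdot c_1,\ L_2\cdot c_1,\ \chi-\rk)\in\Lambda. \]
We write $i_*w$ for the numerical class of its pushforward to $X$. For $E\in D^b(X)$ let $E_K$ be the restriction to the generic fiber, where $K=\BC(\p^1)$, and let $v(E)$ be the Mukai vector of $E_K$. Then
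\[ [E(\omega_1)]=[E]+i_*v(E),\qquad\chi(i_*w,E)=(w,v(E)). \]
Ideal sheaves of curves of degree $d$ over $\p^1$ have $v(E)=v:=(1,0,-t)$. We identify $\Lambda/\BZ v$ with the exponent lattice $\BZ^3$ by
\[ x^w=q_1^mq_2^np^{s+tr}, \]
and so view $h$ and $\ell_\theta$ as forms on $\Lambda$.

\subsection{Sheaves on the fibers}
A $\mu_H$-stable torsion-free sheaf on a geometric fiber satisfies
\begin{equation}\label{eq:Mukai}
w^2\geq-2.
\end{equation}
On a smooth fiber this follows from Mukai's inequality and the Hodge index theorem. On a nodal fiber, pull the sheaf back to the resolution and divide by torsion. The result is simple, has no higher direct image, and has Euler characteristic at least that of the original sheaf, so the same argument applies. Passing to stable factors, semistable sheaves of rank $r>0$ supported on fibers satisfy the Bogomolov inequality $w^2\geq-2r^2$.

Let $J(w)$ be the Joyce-Song invariant \cite{JS} of Gieseker semistable sheaves of class $i_*w$. It is independent of the polarization, because the Euler form vanishes on these classes. Write
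\[ -2E_4E_6/\Delta=\sum_n\Omega_nq^n,\qquad\Omega(w)=\Omega_{w^2/2}. \]

\begin{lem}\label{lem:J}
If $r>0$, or if $r=0$ and $\beta>0$, then $J(w)=\sum_{a|w}a^{-2}\,\Omega(w/a)$.
\end{lem}
\begin{proof}
We use the product formula of Gholampour, Sheshmani and Toda \cite[Theorem 3]{GST}, with classes written as Mukai vectors as in \cite{TodaK3}. It says that for $\beta=(m,n)>0$ and $k>0$ the coefficient of $q_1^mq_2^np^k$ in $\log\Z_0$ is
\begin{equation}\label{eq:GST}
-\sum_{r\geq0}(k+2r)\,J(r,\beta,r+k).
\end{equation}
By \eqref{eq:KKV} and the expansion $1/\phi_{-2,1}=\sum_{r\geq0,\,s\geq1}(r+s)q^{rs}p^{s-r}$, the same holds with $J$ replaced by the right side $J'$ of the claim. Both $J$ and $J'$ are invariant under tensoring with $\CO(H)$. For $r>0$ both vanish on $w=(r,\beta,r+k)$ unless $w^2+2r^2=\beta^2-2rk\geq0$.

Given $w=(r,\beta,r+k)$, tensor with a high power of $\CO(H)$. This preserves $\beta^2-2rk$, makes $\beta$ effective, and makes $k$ arbitrarily large. Then the terms of \eqref{eq:GST} of rank greater than $r$ vanish, and $J(w)=J'(w)$ follows by induction on $r$.
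\end{proof}

\subsection{Stability conditions}
Choose a rational number $b>0$ so close to $H\cdot y$, and with denominator $r_0$ so large, that
\[ \eta:=y_1y_2-t-\frac{(b-H\cdot y)^2}{2H^2}>\frac1{r_0^2}. \]
Define
\[ \rho(w)=h(w)+br,\qquad Z_\theta=-\ell_\theta+i\rho. \]
The vector $v$ has phase $\frac12$ for all $\theta$. After tensoring with $\CO(-D_0)$ and adding a multiple of $\rho$ to the real part, $Z_\theta$ becomes
\[ -s+\Big(\frac{b'^2}{2H^2}+\eta+\theta b\Big)r+i(h-b'r),\qquad b'=-b-H\cdot D_0. \]
In particular its kernel is negative definite. By \eqref{eq:Mukai}, a stable sheaf of slope $\mu=h/r$ has $s/r\leq\mu^2/2H^2+1/r^2$, and $r\geq r_0$ if $\mu$ is close to $b'$. So for all $\theta\geq0$ these are the central charges of tilt stability at points above the Le Potier function of the family.

For a flat projective family of lci surfaces, every rational point above the Le Potier function defines a stability condition over the base in the sense of \cite{BLMNPS}; see \cite[Theorem 1.1 and Section 9]{LM}. We list the consequences that we need, from \cite[Parts II--IV]{BLMNPS}. They hold for rational $\theta\geq0$, on $X$ and on its base change to any smooth finite cover $C\to\p^1$.

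\begin{enumerate}
\item[(a)] There is a torsion pair $(\CT,\CF)$ on coherent sheaves which separates slopes $>-b$ from slopes $\leq-b$, both on the generic fiber and for sheaves supported on fibers. Its tilt $\CA$ is noetherian. Let $\CE\subset\CA$ consist of the objects with no non-zero subobject supported on fibers. These are the complexes whose restrictions $E_c$ to all fibers lie in the tilted hearts $\CA_c$, and they form an open substack. For $E\in\CE$, subobjects of $E_K$ correspond to subobjects $E'$ with $E/E'\in\CE$.
\item[(b)] Every semistable object on the generic fiber extends to some $E_0\in\CE$ all of whose fibers are semistable.
\item[(c)] Semistable objects on the fibers with bounded $|Z_\theta|$ form a bounded family, locally uniformly in $\theta$. Those of a fixed class have a good moduli space proper over the base. Quot spaces of destabilizing quotients are of finite type.
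\end{enumerate}

We call $E\in\CE$ a \emph{model} of $E_K$, and we call tensoring with a line bundle from the base a \emph{twist}. Choose $A\in K(X)_\BQ$ with $\chi(A,i_*w)=-\ell_\theta(w)$, and a rational linear function $\delta$ on numerical classes with $\delta(i_*w)=\rho(w)$. Define the \emph{energy} and the \emph{slope} by
\[ \en(E)=\chi(A,E),\qquad\mu(E)=\delta(E)/\rho(v(E)). \]
On a cover, $\en$ and $\delta$ are defined by pushing forward to $X$. If $E_K$ has phase $\frac12$, a twist of degree one preserves $\en$ and raises $\mu$ by one.

Call $\theta$ \emph{general} if no fiber carries a strictly semistable object of class $v$, and a \emph{wall} otherwise. A proper non-zero factor $w$ of such an object has $0<\rho(w)<b$. Since $r$ is an integer, this forces
\begin{equation}\label{eq:h}
h(w)\neq0.
\end{equation}
So the walls are rational, and by (c) they are discrete. For general $\theta$ let $\CQ_\theta$ be the collection of all models of $Z_\theta$-stable objects of class $v$.

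\subsection{Boundedness}

\begin{lem}\label{lem:models}
Let $E_0\in\CE$, on $X$ or on a cover, have semistable fibers of phase $\frac12$ and geometrically stable generic fiber. Every model $E$ of this generic fiber has $\en(E)\geq\en(E_0)$. The models of bounded energy form a bounded family up to twists.
\end{lem}
\begin{proof}
After a twist we may assume that $E\subset E_0$ and that $E\not\subset E_0(-c)$ for all points $c$ of the base. Let $Q=E_0/E$. For a local parameter $\varpi$ at $c$, the layers $Q_j=\varpi^jQ/\varpi^{j+1}Q$ form a chain of surjections
\[ E_{0,c}\to Q_0\to Q_1\to\cdots \]
in $\CA_c$, and the first is not an isomorphism. By semistability, $Q_j$ has Harder-Narasimhan phases in $[\frac12,1]$. So $\ell_\theta(Q_j)\geq0$, and the mass of $Q_j$ is at most $\ell_\theta(Q_j)+\rho(v(E_0))$. The sum of the $\ell_\theta(Q_j)$ over all $c$ and $j$ is $\en(E)-\en(E_0)$. By (c) it remains to bound the number of non-zero layers.

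The number of layers with $\ell_\theta>0$ is bounded, since $\ell_\theta$ is rational. The others are proper quotients of $E_{0,c}$ of phase $\frac12$. The Quot space of such quotients is of finite type and has empty generic fiber, so it lies over a finite subscheme of the base. If $Q_j\cong\dots\cong Q_{j+N}$, then $\varpi^jQ/\varpi^{j+N+1}Q$ is a quotient of $E_0/\varpi^{N+1}E_0$ which is flat over $\CO/\varpi^{N+1}$, as in Langton's argument. Hence $N$ is bounded. Finally, the number of different quotients of phase $\frac12$ in a chain is at most the Jordan-H\"older length of $E_{0,c}$.
\end{proof}

\begin{lem}\label{lem:general}
For general rational $\theta$, the objects of $\CQ_\theta$ whose energy is bounded above form a bounded family up to twists.
\end{lem}
\begin{proof}
Let $\mathcal M\to\p^1$ be the proper moduli space of stable objects of class $v$. It is fine, as $v$ has rank one and $\pi$ has a section. In the previous proof no layers of phase $\frac12$ now occur. So by (b) it suffices to bound the sections of $\mathcal M$ of bounded energy.

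The energy of a section is its degree on the determinant $\BQ$-line bundle defined by $A$. On $\mathcal M_K$ this is a positive multiple of the Bayer-Macr\`i class, which is ample \cite{BaMa}. Choose sections of a power which embed $\mathcal M_K$ in $\p^N_K$. They extend to $\mathcal M$ after a fixed twist. So bounded energy implies bounded height in $\p^N(K)$. Points of bounded height are parametrized by a scheme of finite type. By properness and noetherian induction, their extensions to sections form a bounded family.
\end{proof}

Let $\alpha_0$ be the numerical class of rank one with trivial determinant, curve class $(d,0,0)$ and $\ch_3=0$. The objects of $\CQ_\theta$ are simple. Let $\DT_\theta(\alpha)$ be the Behrend-weighted Euler characteristic of the moduli space of those of class $\alpha$, and set
\[ \Z(\CQ_\theta)=\sum_{w\in\Lambda/\BZ v}(-1)^{(v,w)}\,\DT_\theta(\alpha_0-i_*w)\,x^w. \]
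By Lemma~\ref{lem:general} this sum is $\ell_\theta$-finite.

Now let $\theta$ be a wall, and fix a semistable object $E_\star$ of class $v$ on the generic fiber. Let $\CB\subset\CE$ consist of the models of semistable objects of phase $\frac12$ whose stable factors form a sub-multiset of those of $E_\star$. The subobjects in $\CB$ of an object, with quotient in $\CB$, form a modular lattice of finite length. On this lattice $\rho$ and $h$ are additive. The function $\delta$ is supermodular, because saturation does not decrease it, and it is bounded above by induction on the length. So Harder-Narasimhan filtrations exist in $\CB$ for all the slopes
\[ \mu_T=(\delta+Th)/\rho,\qquad T\in\mathbb R, \]
where $h$ and $\rho$ are evaluated on $v(E)$. Note that $\mu_0=\mu$.

\begin{lem}\label{lem:B}
The energy is bounded below on $\CB$. The $\mu$-semistable objects of $\CB$ with $0\leq\mu<1$ and bounded energy form a bounded family.
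\end{lem}
\begin{proof}
Pass to a Galois cover $C$ over which all stable factors of $E_\star$ are geometrically stable. Pullback preserves $\mu$-semistability, since the Harder-Narasimhan filtration descends. An object is a direct summand of the pushforward of its pullback, so it suffices to bound the pullbacks.

Filter $E$ by choosing $F_i=E_i/E_{i-1}$ to be a saturated subobject of $E/E_{i-1}$ whose generic fiber is stable of phase $\frac12$, and whose slope $n_i$ is maximal. By (b) and Lemma~\ref{lem:models}, each $\en(F_i)$ is bounded below. This proves the first claim. If $\en(E)$ is bounded, the $F_i$ are then bounded up to twists, and we must bound the $n_i$.

We claim that $n_{i+1}\leq n_i+O(1)$. Suppose that $n=n_{i+1}-n_i$ is large, and consider the class of the extension $E_{i+1}/E_{i-1}$ in the exact sequence
\[ H^1(C,\mathcal Hom_\pi(F_{i+1},F_i))\to\mathrm{Ext}^1(F_{i+1},F_i)\to H^0(C,\mathcal Ext^1_\pi(F_{i+1},F_i)). \]
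The sheaves here are members of a bounded family, twisted in degree $-n+O(1)$. So the image of the class on the right is torsion, and is killed by a divisor $D_1$ of bounded degree. After pulling back to $F_{i+1}(-D_1)$, the class comes from $H^1(\mathcal N)$, where $\mathcal N$ is zero or a line bundle of degree $-n+O(1)$.

For a line bundle $\mathcal N'$ of suitable degree $n/2+O(1)$, multiplication by this class $H^0(\mathcal N')\to H^1(\mathcal N\otimes\mathcal N')$ has a kernel by Riemann-Roch. Let $D_2$ be the divisor of a section in the kernel. Then $F_{i+1}(-D_1-D_2)$ lifts to a subobject of $E/E_{i-1}$. By maximality $n_{i+1}-n/2-O(1)\leq n_i$, which proves the claim.

If $E$ is semistable then $n_1\leq\mu(E)$. So all $n_i$ are bounded above. Their weighted average is $\mu(E)$, so they are also bounded below.
\end{proof}

\subsection{Crossing a wall}
We use Joyce's Hall algebra, with the subobject written on the left. The logarithms $\epsilon_\alpha$ of the characteristic functions of semistable objects of a fixed slope lie in a Lie subalgebra. Behrend-weighted integration is a homomorphism from it to the Lie algebra with basis $e_\alpha$ and bracket
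\[ [e_\alpha,e_{\alpha'}]=(-1)^{\chi(\alpha,\alpha')}\chi(\alpha,\alpha')\,e_{\alpha+\alpha'}. \]
It sends $\epsilon_\alpha$ to $-e_\alpha$ times the generalized Donaldson-Thomas invariant. See \cite{JS} for sheaves and \cite{Toda,FT} for complexes. Any bounded family in $\CE$ lies in a standard tilt of $\mathrm{Coh}(X)$ with respect to $H+N\omega_1$ for $N\gg0$, so these results apply.

\begin{prop}\label{prop:wall}
Let $\theta>0$ be a wall, and let $\CQ_\pm$ be the collections $\CQ_{\theta\pm\epsilon}$ for small $\epsilon>0$. There is a finite product $D$ of binomials $1-x^\xi$, with $\ell_\theta(\xi)=0$ and $h(\xi)>0$, such that $D\,\Z(\CQ_+)=D\,\Z(\CQ_-)$.
\end{prop}
\begin{proof}
Let $N$ bound the Jordan-H\"older lengths of semistable objects of class $v$ on the generic fiber. Let $v'$ run through the finitely many classes of their proper non-zero subobjects of phase $\frac12$. Put $D=\prod_{v'}(1-x^{2v'})^N$. By \eqref{eq:h} this has the required form up to a monomial and a sign.

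The S-equivalence class of $E_K$ defines a constructible map from $\CQ_\pm$ to the space of sections of the good moduli space. Each coefficient of the claimed identity involves finitely many moduli spaces, and we may integrate along the fibers of this map. So we may restrict $\CQ_\pm$ to the objects with $E_K$ S-equivalent to a fixed $E_\star$, and work in $\CB$.

The \emph{type} of an object of $\CB$ is its numerical class together with its multiset of stable factors. Let $1^T_\alpha$ be the characteristic function of $\mu_T$-semistable objects of type $\alpha$. By Lemma~\ref{lem:B} and induction on the length, the $1^0_\alpha$ are constructible. Fix $\alpha$ with $v(\alpha)=v$. An object of type $\alpha$ lies in $\CQ_\pm$ if and only if $\pm h<0$ on all proper non-zero subobjects of $E_K$ of phase $\frac12$. Equivalently, it is $\mu_T$-semistable for all $\pm T\gg0$.

For a decomposition $\alpha=\alpha_1+\dots+\alpha_n$ into $\mu$-semistable types, write $v_j=v(\alpha_j)$ and $m_j=\mu(\alpha_j)$, and put
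\[ \mathsf h_i=\sum_{j\leq i}h(v_j),\qquad\mathsf d_i=\sum_{j\leq i}\rho(v_j)\big(m_j-\mu(\alpha)\big). \]
Invert the Harder-Narasimhan recursion for $\mu_T$ as in \cite{Rei}, and expand each factor by the recursion for $\mu$. With $[\,\cdot\,]$ denoting the truth value, we get
\begin{equation}\label{eq:HN}
1^T_\alpha=\sum S^T\cdot1^0_{\alpha_1}*\dots*1^0_{\alpha_n},\qquad S^T=\prod_{i=1}^{n-1}\Big([m_i>m_{i+1}]-[\mathsf d_i+T\mathsf h_i>0]\Big).
\end{equation}
By Lemma~\ref{lem:B}, the sums in this computation are finite on each Harder-Narasimhan stratum for $\mu$.

We now let $T\to\pm\infty$. By Lemma~\ref{lem:B}, each $\alpha_j$ is the twist of degree $\lfloor m_j\rfloor$ of one of finitely many types. As the total class is fixed,
\[ \sum_i(m_i-m_{i+1})\mathsf h_i=\sum_jm_jh(v_j)=O(1). \]
If $S^T\neq0$, then $(m_i-m_{i+1})(\mathsf d_i+T\mathsf h_i)\leq0$ for all $i$. Summing over $i$ gives
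\[ \sum_j\rho(v_j)(m_j-\mu(\alpha))^2=O(|T|), \]
and so $\mathsf d_i=O(|T|^{1/2})$. By \eqref{eq:h}, the sign of $\mathsf d_i+T\mathsf h_i$ is then that of $T\mathsf h_i$ for large $|T|$. Conversely, set
\[ S^\pm=\prod_{i=1}^{n-1}\Big([m_i>m_{i+1}]-[\pm\mathsf h_i>0]\Big). \]
If $S^\pm\neq0$, the terms $(m_i-m_{i+1})\mathsf h_i$ all have the same sign, so they are bounded. Thus $S^\pm$ has finite support, and $S^T=S^\pm$ for $\pm T\gg0$. Hence \eqref{eq:HN} with coefficients $S^\pm$ is the characteristic function of $\CQ_\pm$ in type $\alpha$.

Written in the $\epsilon$'s, this expression is a Lie polynomial \cite[Theorem 5.4]{Joyce}. By Dynkin's lemma we may replace each word of length $l$ by $1/l$ times its iterated bracket. Integrating gives
\[ \DT_\pm(\alpha)=\sum S^\pm\cdot P(\alpha_1,\dots,\alpha_n), \]
where $P$ is the same for both signs. Twists preserve the generalized Donaldson-Thomas invariants and change the Euler pairings linearly. So $P$ is a quasi-polynomial in the degrees $a_j$ of the twists of the $\alpha_j$, of period two and degree less than $N$.

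Fix the $\alpha_j$ up to twists; there are finitely many choices for each total energy. We sum over the differences $b_i=a_i-a_{i+1}$. The monomial $x^w$ depends on them through $\prod_iX_i^{b_i}$, where $X_i=x^{-(v_1+\dots+v_i)}$. For some integer $c_i$, the $i$-th factor of $S^\pm$ is $[b_i\geq c_i]$ for one sign and $-[b_i<c_i]$ for the other. For a quasi-polynomial $f$ of period two and degree less than $N$ we have the identity of Laurent polynomials
\[ (1-X^2)^N\sum_{j\geq c}f(j)X^j=-(1-X^2)^N\sum_{j<c}f(j)X^j. \]
Applying it in each variable $b_i$ proves the claim.
\end{proof}

\subsection{The large volume limit}
For $\theta\gg0$ the stable objects of class $v$ on the generic fiber are the ideal sheaves \cite[\S14]{BrK3}. Let $\CQ_\infty$ be the collection of their models. The ring $\widehat\CS$ attached to $(\ell_\theta,h)$ does not depend on $\theta$.

\begin{prop}\label{prop:large}
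In $\widehat\CS$ we have
\[ \DT_d=\Z(\CQ_\infty)\prod_{r<0,\ \rho(w)\geq0}(1-x^w)^{(v,w)\,\Omega(w)}. \]
\end{prop}
\begin{proof}
Let $\CT_0\subset\CT$ and $\CF_0\subset\CF$ be the sheaves supported on fibers. Let $\mathcal G$ consist of the sheaves $E$ such that $E_K$ is an ideal sheaf of class $v$ and $\mathrm{Hom}(\CT_0,E)=0$. Then $\CQ_\infty=\mathcal G\cap\CT$.

A sheaf lies in $\mathcal G$ exactly when its torsion subsheaf lies in $\CF_0$ and the quotient lies in the collection $\mathcal I$ of twists of ideal sheaves of degree $d$. Decomposing it instead by $(\CT,\CF)$, we obtain
\[ 1_{\CF_0}*1_{\mathcal I}=1_{\mathcal G}=1_{\CQ_\infty}*1_{\CF_0}. \]
The semistable sheaves in $\CF_0$ have classes $-w$ with $r<0$ and $h(w)\geq b|r|$. So a bound on $h$ bounds the number and the ranks of the semistable factors. A further bound on $\ell$ leaves finitely many classes, by the Bogomolov inequality. Hence these products, and the conjugation of $1_{\mathcal I}$ by $1_{\CF_0}$, are finite in each class, and they give series in $\widehat\CS$.

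Write $1_{\CF_0}$ as the ordered product of the exponentials of the $\epsilon$'s for Gieseker stability, and integrate. Since fiber classes commute, we find
\[ \Z(\CQ_\infty)=\DT_d\cdot\exp\Big(\sum_{r<0,\ \rho(w)\geq0}(v,w)\,J(-w)\,x^w\Big). \]
The signs in the bracket are absorbed by those in the definition of $\Z(\CQ_\infty)$. Now use Lemma~\ref{lem:J}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:W}}
By \eqref{eq:KKV}, $\mathsf B_\lambda/\Z_0$ is a Laurent polynomial times $\prod_{h(\xi)>0}(1-x^\xi)^{c_\lambda(mn,k)}$. We split $\psi_\lambda$ into a polar and a finite part, using the Appell-Lerch sum
\[ \mathsf A_t=\sum_{r\in\BZ}q^{tr^2}p^{2tr}\frac{pq^r}{(1-pq^r)^2}=\sum_{r,j\in\BZ}\big([r\geq0]-[j<0]\big)\,j\,q^{tr^2+jr}p^{2tr+j}. \]
The function $\psi_\lambda-2E_4E_6\mathsf A_t/\Delta$ is holomorphic in $z$, has $q$-order at least $-1$, and obeys the elliptic transformation law of index $t$. So its coefficients $c'(n,k)\in\BZ$ vanish unless $4tn-k^2\geq-4t-t^2$.

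In the polar part put $s=tr+j$, so that $j=-(v,w)$. Combining with \eqref{eq:DTPT} and Proposition~\ref{prop:large}, we find that up to a factor in $\BC((p))$ and a monomial, $\Phi_d$ equals
\begin{equation}\label{eq:final}
\Z(\CQ_\infty)\cdot\prod_{h(\xi)>0}(1-x^\xi)^{c'(mn,k)}\cdot\prod_{h(w)>0}(1-x^w)^{([\rho(w)\geq0]-[(v,w)>0])\,(v,w)\,\Omega(w)}.
\end{equation}

We claim that each of the two products has only finitely many non-trivial factors with $\ell\leq C$. It suffices to show that $\ell$ is positive on every limit direction of the vectors which occur. For the first product these directions lie in $\CC^\vee$, where $\ell$ is positive.

For the second product, a limit direction $w\neq0$ satisfies
\[ w^2\geq0,\qquad h(w)\geq0,\qquad\rho(w)\,(v,w)\leq0. \]
Let $\theta\geq0$. The hyperplane $\ker\ell_\theta$ has signature $(1,2)$ and contains $v$. The forms $\rho$ and $(v,\cdot)$ on it have negative definite kernels and are positive on $v$. So their product is positive on every non-zero vector of $\ker\ell_\theta$ of non-negative square. Therefore $\ell(w)+\theta h(w)\neq0$ for all $\theta\geq0$. If $h(w)>0$, this gives $\ell(w)>0$.

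If $h(w)=0$, the inequalities give $rs\leq0$ and $r(tr-s)\leq0$, and so $w=(0,0,s)$. We must exclude $s<0$. A vector occurring in the product and close to that direction has $(v,w)>0$. So it has $\rho(w)<0$, and hence $r<0$ and $0<h(w)<b|r|$. Then $2rs\leq h(w)^2/H^2+2$ gives $s=O(|r|)$, which is a contradiction. This proves the claim.

Let $\theta>0$ be small, rational and general. By the claim, after multiplication by finitely many binomials with $h(\xi)>0>\ell_\theta(\xi)$, both products in \eqref{eq:final} lie in $\CS_{\ell_\theta,h}$. Finitely many walls separate $\CQ_\theta$ from $\CQ_\infty$. So Proposition~\ref{prop:wall} gives a product $D$ of such binomials with $D\,\Z(\CQ_\infty)=D\,\Z(\CQ_\theta)$. On the support of the left side $h$ is bounded below, and the right side is $\ell_\theta$-finite. Hence this series also lies in $\CS_{\ell_\theta,h}$, and $\ell_\theta$ is admissible. \qed

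\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Theorem~\ref{thm:criterion}. By Lemma~\ref{lem:PS} and Proposition~\ref{prop:W}, only (J) remains. By \eqref{eq:psi},
\[ \sum_ka(0,k)p^k=\sum_{\alpha^2=2}\frac{p^{(\alpha,\lambda)}-2+p^{-(\alpha,\lambda)}}{p-2+p^{-1}}. \]
The roots of $E_8$ satisfy $\sum(\alpha,\lambda)^2=120d$ and $\sum(\alpha,\lambda)^4=144d^2$. It follows that
\[ a(0,0)=2\kappa,\qquad\sum_ka(0,k)=120d,\qquad\sum_kk^2a(0,k)=24d^2-20d. \]
The number $\kappa$ is even, since it is twice the pairing of $\lambda$ with a Weyl vector. The factors of $\mathsf B_\lambda$ which do not involve $q_1$ multiply to the theta block
\[ \vartheta=\Delta(\tau_2)^{5d}\prod_{k>0}\phi_{-2,1}(\tau_2,kz)^{a(0,k)/2}, \]
which has weight $\kappa$ and index $6d^2-5d$.

Let $\bb_m\in H_2(\p^1\times\p^1,\BZ)$ be the class of degree $d$ on $\omega_1$ and $m$ on $L_1$. Let $V_m$ be the Hecke operators of \cite{EZ}. By \eqref{eq:KKV},
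\[ \Phi_d=q_1^{5d}\,\vartheta\cdot\exp\Big(-\sum_{m\geq1}(\psi_\lambda|V_m)(\tau_2,z)\,q_1^m\Big)\cdot\sum_{m\geq d}Z^X_{\bb_m}\,q_1^m. \]
The form $\psi_\lambda$ has weight $0$ and index $t$, so $\psi_\lambda|V_m$ is a formal Jacobi form of weight $0$ and index $tm$. By Proposition~\ref{prop:J}, $Z^X_{\bb_m}$ has weight $0$ and index $d(m-d)-m=tm-d^2$. Thus the coefficient of $q_1^{m+5d}$ in $\Phi_d$ has weight $\kappa$ and index
\[ tm-d^2+6d^2-5d=t(m+5d). \qedhere \]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quasi}]
The $u^j$-coefficient of a form of weight $w$ in $\M$ lies in $\BC[[q_1]]\otimes\QMod_{w+j}$ and is symmetric. So it lies in $(\QMod_{w+j}\otimes\QMod_{w+j})^{\BZ_2}$, which is $\QMod_{w+j}(O^+(U\oplus U))$ by \cite{OW}. Every form in $\M$ is annihilated by the derivation
\[ \frac d{dG_2(q_2)}-2tu^2q_1\frac d{dq_1}. \]
In particular its leading $u$-coefficient is a modular form. Write $\Phi_d=F/G$ with $F,G\in\M$, and let $g$ be the leading $u$-coefficient of $G$.
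\end{proof}

\begin{thebibliography}{99}
\bibitem{Aoki} H. Aoki, \emph{Estimating Siegel modular forms of genus 2 using Jacobi forms}, J. Math. Kyoto Univ. 40 (2000).
\bibitem{AIP} H. Aoki, T. Ibukiyama, C. Poor, \emph{Formal series of Jacobi forms}, arXiv:2412.18746.
\bibitem{BLMNPS} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry, P. Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES 133 (2021).
\bibitem{BaMa} A. Bayer, E. Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014).
\bibitem{BCR} S. Beentjes, J. Calabrese, J. Rennemo, \emph{A proof of the Donaldson-Thomas crepant resolution conjecture}, Invent. Math. 229 (2022).
\bibitem{BHW} P. Berglund, M. Henningson, N. Wyllard, \emph{Special geometry and automorphic forms}, Nuclear Phys. B 503 (1997).
\bibitem{BrK3} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).
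\bibitem{Br} T. Bridgeland, \emph{Hall algebras and curve-counting invariants}, J. Amer. Math. Soc. 24 (2011).
\bibitem{BG} E. Brugall\'e, P. Georgieva, \emph{Pencils of quadrics and Gromov-Witten-Welschinger invariants of $\BC P^3$}, Math. Ann. 365 (2016).
\bibitem{BR} J. H. Bruinier, M. Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier-Jacobi series}, Forum Math. Pi 3 (2015).
\bibitem{BM} T.-H. Buelles, M. Moreira, \emph{Weyl symmetry for curve counting invariants via spherical twists}, arXiv:2108.06751.
\bibitem{CG} T. Coates, A. Givental, \emph{Quantum Riemann-Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).
\bibitem{DIW} A. Doan, E.-N. Ionel, T. Walpuski, \emph{The Gopakumar-Vafa finiteness conjecture}, arXiv:2103.08221.
\bibitem{DPS} C. Doran, B. Pioline, T. Schimannek, \emph{Enumerative geometry and modularity in two-modulus K3-fibered Calabi-Yau threefolds}, arXiv:2408.02994.
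\bibitem{EZ} M. Eichler, D. Zagier, \emph{The theory of Jacobi forms}, Birkh\"auser, 1985.
\bibitem{FT} S. Feyzbakhsh, R. P. Thomas, \emph{Rank $r$ DT theory from rank $0$}, Duke Math. J. 173 (2024).
\bibitem{GST} A. Gholampour, A. Sheshmani, Y. Toda, \emph{Stable pairs on nodal K3 fibrations}, Int. Math. Res. Not. (2018), arXiv:1308.4722.
\bibitem{GP} T. Graber, R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).
\bibitem{Gri} V. Gritsenko, \emph{Irrationality of the moduli spaces of polarized abelian surfaces}, Int. Math. Res. Not. (1994).
\bibitem{HM} J. Harvey, G. Moore, \emph{Algebras, BPS states, and strings}, Nuclear Phys. B 463 (1996).
\bibitem{HeM} M. Henningson, G. Moore, \emph{Counting curves with modular forms}, Nuclear Phys. B 472 (1996).
\bibitem{HKK} M.-x. Huang, S. Katz, A. Klemm, \emph{Topological string on elliptic CY 3-folds and the ring of Jacobi forms}, J. High Energy Phys. (2015).
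\bibitem{IPY} T. Ibukiyama, C. Poor, D. Yuen, \emph{Jacobi forms that characterize paramodular forms}, Abh. Math. Semin. Univ. Hambg. 83 (2013).
\bibitem{IP} E.-N. Ionel, T. Parker, \emph{The Gopakumar-Vafa formula for symplectic manifolds}, Ann. of Math. 187 (2018).
\bibitem{KMPS} A. Klemm, D. Maulik, R. Pandharipande, E. Scheidegger, \emph{Noether-Lefschetz theory and the Yau-Zaslow conjecture}, J. Amer. Math. Soc. 23 (2010).
\bibitem{Li} J. Li, \emph{A degeneration formula of GW-invariants}, J. Differential Geom. 60 (2002).
\bibitem{LM} Z. Liu, T. Mao, \emph{Tilt-stability on singular schemes and Bogomolov-Gieseker-type inequalities}, arXiv:2605.13808.
\bibitem{MP} D. Maulik, R. Pandharipande, \emph{A topological view of Gromov-Witten theory}, Topology 45 (2006).
\bibitem{Nes} D. Nesterov, \emph{Quasimaps to moduli spaces of sheaves}, arXiv:2111.11417.
\bibitem{OP1} G. Oberdieck, A. Pixton, \emph{Holomorphic anomaly equations and the Igusa cusp form conjecture}, Invent. Math. 213 (2018).
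\bibitem{OP} G. Oberdieck, A. Pixton, \emph{Gromov-Witten theory of elliptic fibrations: Jacobi forms and holomorphic anomaly equations}, Geom. Topol. 23 (2019), arXiv:1709.01481.
\bibitem{OS} G. Oberdieck, J. Shen, \emph{Curve counting on elliptic Calabi-Yau threefolds via derived categories}, J. Eur. Math. Soc. 22 (2020).
\bibitem{OW} G. Oberdieck, B. Williams, \emph{Quasi-modular forms for the orthogonal group and Gromov-Witten theory of Enriques surfaces}, arXiv:2505.09535.
\bibitem{PT} R. Pandharipande, R. P. Thomas, \emph{The Katz-Klemm-Vafa conjecture for K3 surfaces}, Forum Math. Pi 4 (2016).
\bibitem{Pardon} J. Pardon, \emph{Universally counting curves in Calabi-Yau threefolds}, arXiv:2308.02948.
\bibitem{Rei} M. Reineke, \emph{The Harder-Narasimhan system in quantum groups and cohomology of quiver moduli}, Invent. Math. 152 (2003).
\bibitem{Joyce} D. Joyce, \emph{Configurations in abelian categories IV. Invariants and changing stability conditions}, Adv. Math. 217 (2008).
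\bibitem{JS} D. Joyce, Y. Song, \emph{A theory of generalized Donaldson-Thomas invariants}, Mem. Amer. Math. Soc. 217 (2012).
\bibitem{TodaK3} Y. Toda, \emph{Stable pairs on local K3 surfaces}, J. Differential Geom. 92 (2012).
\bibitem{Toda} Y. Toda, \emph{Hall algebras in the derived category and higher-rank DT invariants}, Algebr. Geom. 7 (2020).
\end{thebibliography}

\end{document}
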